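\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\title{Existence of quasi-spheres in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\begin{abstract}
We prove that real hyperbolic $3$-space embeds quasi-isometrically in the
fundamental group of every closed, negatively curved manifold of dimension at
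least six. No pinching is assumed. This follows from a two-dimensional
analogue of Tukia's quasi-arc theorem for the boundary at infinity.
\end{abstract}

\maketitle

\section{Introduction}

By general position, a map from a surface to a manifold of dimension at least
five can be approximated by embeddings. We prove a quasisymmetric form of this
fact for the boundaries of closed, negatively curved manifolds.

For curves the corresponding problem is well understood. Tukia~\cite{Tu}
proved that arcs in complete, doubling, linearly connected spaces can be
approximated by quasi-arcs, and Mackay~\cite{Ma} found a short proof. Bonk and
Kleiner~\cite{BK2} deduced from Tukia's theorem that every hyperbolic group
which is not virtually free contains a quasi-isometric copy of $\HH^2$. Mackay
and Sisto~\cite{MS} extended this to a large class of relatively hyperbolic
groups.

These results rest on the fact that a doubling arc of bounded turning has a
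quasisymmetric parametrization~\cite{TV}. For a surface, local connectivity is
not enough, and conformal moduli must be controlled on all
scales~\cite{BK1}. Indeed, when the boundary of a hyperbolic group is a
$2$-sphere, finding a copy of $\HH^3$ in the group amounts to Cannon's
conjecture, proved recently in~\cite{OA}. Extra dimensions do not by
themselves remove the difficulty: in every dimension there are Hadamard
manifolds of pinched negative curvature which contain no quasi-isometric copy
of $\HH^3$ (see the final remarks). We know of no earlier general existence
theorem for closed manifolds of dimension greater than three.

Recall that an embedding $f$ of metric spaces is {\em $\eta$-quasisymmetric},
where $\eta$ is a homeomorphism of $[0,\infty)$, if $d(x,y)\le a\,d(x,z)$
implies $d(fx,fy)\le\eta(a)\,d(fx,fz)$. Let $T=\R^2/\mathbb{Z}^2$ be the flat
torus.

\begin{thm}\label{thm-main}
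Let $M$ be a closed Riemannian manifold of negative sectional curvature with
$\dim M\ge6$, and let $Z$ be the boundary of its universal cover, with a visual
metric. Then every continuous map $T\to Z$ is a uniform limit of
quasisymmetric embeddings. These can be chosen locally $\eta$-quasisymmetric,
where $\eta$ depends only on $M$ and the visual metric.
\end{thm}

The same holds for maps of a square, since they extend to $T$ by reflection.

\begin{cor}\label{cor-main}
For every such $M$ there is a quasi-isometric embedding $\HH^3\to\pi_1(M)$.
In particular, $Z$ contains a quasisymmetric copy of the round $2$-sphere.
\end{cor}

As in~\cite{Tu,Ma}, we improve a map on a sequence of scales and pass to the
limit. General position separates the sheets of a surface on one scale, but it
makes the surface more crowded on the next. The main point is that crowding
can be undone without losing control of the parametrization
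(Proposition~\ref{prop-spread}). To do this we replace the edges of a tiling
by random paths and its faces by random discs, which are inserted into the
tiles by uniformization. The paths come from a capacity estimate
(Proposition~\ref{prop-cap}), and this is where the cocompact group action is
essential.

The capacity estimate is close in method to two earlier works. Its
submultiplicative inequality is of the kind proved by Bourdon and
Kleiner~\cite{BoK}. Record scales, path envelopes, and the comparison of a
limit function with its translates are all used, for $2$-sphere boundaries,
in~\cite{OA}. We prove everything we need from these methods.

\section{Main Results}\label{sec-main}

Let $Y$ be the universal cover of $M$, let $\Gamma=\pi_1(M)$, and write
$\dim M=n+1$, so that $Z$ is a topological $n$-sphere. We always assume
$n\ge3$. Scale the metric so that the curvature lies in $[-b^2,-1]$. Visual
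metrics are quasisymmetrically equivalent, so we may use one, $\varrho$, of
parameter one. Each element of $\Gamma$ is bi-Lipschitz on $(Z,\varrho)$. The
letters $C$ and $c$ denote positive constants which depend only on $M$, unless
we indicate otherwise.

A {\em frame} is a point $q\in Z$ together with a Busemann function at $q$.
Geodesics from $q$ identify each horosphere with $X=Z\setminus\{q\}$. This
gives complete Riemannian metrics $|\cdot|_t$ on $X$, $t\in\R$, where the
{\em level} $t$ increases away from $q$. We write $d_t$, $\vol_t$ and
$B_t(x,r)$ for their distances, volumes and closed balls. We use the following
standard facts, all uniform in the frame and the level; see~\cite{HI} for the
comparison geometry of horospheres.

\begin{enumerate}
\item[(G1)] $e^{\tau}|v|_t\le|v|_{t+\tau}\le e^{b\tau}|v|_t$ for $\tau\ge0$.

\item[(G2)] The metrics have bounded curvature. For some $r_0\le\frac1{10}$,
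the injectivity radius exceeds $r_0$ and exponential maps are $2$-bi-Lipschitz
on $r_0$-balls. By passing to a lower level and using (G1), we see that
$\vol_tB_t(x,r)\le Cr^N$ for $r\ge1$, where $N=nb$, and that a
$\Lambda$-Lipschitz map of the circle into $(X,d_t)$ extends to a
$C(\Lambda)$-Lipschitz map of the disc.

\item[(G3)] Frames with a base point $x\in X$ correspond to unit tangent
vectors of $Y$. So any sequence of them subconverges after translation by
elements of $\Gamma$. If the limit frame is centered at $q$, the distances
$d_t$ converge locally uniformly on $Z\setminus\{q\}$.

\item[(G4)] Let $\sigma(y,y')$ be the level at which $y$ and $y'$ have distance
one. Then $e^{-\sigma(y,y')}$ is within a factor $C$ of
$a\,\varrho(y,y')/(\varrho(y,q)\varrho(y',q))$, where $a>0$ depends only on the
frame.
\end{enumerate}

We also need a supply of perturbations. Take finitely many $\Gamma$-invariant
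vector fields spanning $TY$, project them to the horosphere of level $t$, and
multiply them by a small constant to get fields $V_i$. Put
$\Phi_t(a,x)=\exp_x(\sum a_iV_i(x))$ for $|a|\le13$, using the exponential map
of level $t$. The fields span uniformly, so we have:

\begin{enumerate}
\item[(G5)] $\Phi_t$ is $C$-Lipschitz, $d_t(\Phi_t(a,x),x)\le1$, and
$\Phi_t(\cdot,x)$ pushes Lebesgue measure forward to a measure at most
$C\vol_t$.
\end{enumerate}

Fix a frame. A {\em $t$-mesh} is a pair $(f,\cQ)$ of the following kind. The
set $\cQ$ is a finite tiling of $T$ by closed dyadic squares $Q$ of side
$\ell(Q)\le2^{-5}$, which is {\em balanced}: squares that meet have sides within
a factor of two. Thus each square meets at most twelve others. The map
$f:T\to X$ is continuous, and $\diam_tf(Q)\le1$ for all $Q\in\cQ$. The
{\em vertices} of $\cQ$ are the corners of its squares, and they cut the sides
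into {\em edges}. The {\em multiplicity} of the mesh is
\[
 \max_{y\in X}\ \#\{Q\in\cQ: f(Q)\cap B_t(y,1)\ne\emptyset\}.
\]

The following proposition is proved in Section~\ref{sec-spread}.

\begin{prop}\label{prop-spread}
There are constants $\tau_0,\Lambda_0,m_0\ge1$ with the following property.
If $(f,\cQ)$ is an $s$-mesh of multiplicity at most $m$, where $m\ge m_0$, then
there is an $(s+\tau_0)$-mesh $(f',\cQ')$ of multiplicity at most $m/2$ such
that $d_s(f,f')\le\Lambda_0$, and each $Q'\in\cQ'$ lies in some $Q\in\cQ$ with
$2\le\ell(Q)/\ell(Q')\le\Lambda_0$.
\end{prop}

We combine it with a quantitative form of general position.

\begin{lem}\label{lem-sep}
Suppose $n\ge5$. For each $m$ there is $\del=\del(m)>0$ such that, for every
$t$-mesh $(f,\cQ)$ of multiplicity at most $m$, there is a map
$f':T\to(X,d_t)$ which is $C/\ell(Q)$-Lipschitz on each $Q\in\cQ$, and satisfies
$d_t(f,f')\le C$ and
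\begin{equation}\label{eq-sep}
 d_t(f'(Q),f'(Q'))\ge\del\quad\text{for all disjoint }Q,Q'\in\cQ.
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
After a small perturbation, the given map omits a point $q$. Choose a frame at
$q$. For any $t$, the map together with a fine enough uniform tiling is a
$t$-mesh. Repeated use of Proposition~\ref{prop-spread} turns it into a
$t_0$-mesh $(f_0,\cQ_0)$ of multiplicity at most $m_0$, for some $t_0\ge t$.

Let $\Lambda$ bound the displacements in both Proposition~\ref{prop-spread} and
Lemma~\ref{lem-sep}. Put $\del=\del(m_0)$, and choose $\tau_1\ge1$ with
$2\Lambda e^{-\tau_1}\le\del/3$. Given a $t_j$-mesh $(f_j,\cQ_j)$ of
multiplicity at most $m_0$, apply Lemma~\ref{lem-sep}. By (G1), cutting each
square into a fixed number of equal dyadic squares now gives a
$(t_j+\tau_1)$-mesh. Its multiplicity is at most $2^km_0$, with $k$ depending
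only on $M$. Apply Proposition~\ref{prop-spread} $k$ times to get a
$t_{j+1}$-mesh $(f_{j+1},\cQ_{j+1})$ of multiplicity at most $m_0$, where
$t_{j+1}=t_j+\tau_1+k\tau_0$.

An operation performed at level $s$ moves the map at most $\Lambda$ in $d_s$,
and raises the level by at least one. So all operations from level $s$ onwards
move it at most $2\Lambda$ in $d_s$. Hence the $f_j$ converge uniformly to a
continuous map $f$, which by (G4) is as close as we like to the original map
if $t$ is large. For $Q,Q'\in\cQ_j$ we have
\begin{equation}\label{eq-limit}
 \diam_{t_j}f(Q)\le1+4\Lambda,\qquad
 Q\cap Q'=\emptyset\implies d_{t_j}(f(Q),f(Q'))\ge\del/3.
\end{equation}
In particular, $f$ is injective.

For $z\in T$, choose nested squares of the tilings $\cQ_j$ containing $z$, and
let $\ell_j(z)$ be their sides. Then $2\le\ell_j(z)/\ell_{j+1}(z)\le C$. For
$z'\ne z$, let $j$ be the least index with $|z-z'|>5\ell_j(z)$. If $|z-z'|$ is
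small then $j\ge5$. The two points lie in disjoint squares of $\cQ_j$. Since
$|z-z'|\le5\ell_{j-1}(z)<\frac12\ell_{j-5}(z)$, they lie in squares of
$\cQ_{j-5}$ which meet. So \eqref{eq-limit} and (G1) give
\[
 5\ell_j(z)<|z-z'|\le C\ell_j(z),\qquad |\sigma(fz,fz')-t_j|\le C.
\]
The $t_j$ form an arithmetic progression. Comparing these estimates for two
pairs $(z,z')$ and $(z,z'')$, and using (G4), we see that $f$ is locally
$\eta$-quasisymmetric with $\eta(a)=C\max\{a^c,a^C\}$. Finally, a locally
quasisymmetric embedding of a compact space is quasisymmetric~\cite{TV}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
We argue as in~\cite{BK2}. The theorem gives a quasisymmetric embedding of a
round disc in $\partial\HH^3$ into $Z$, with distortion of power type.
By~\cite[Theorems 7.4 and 8.2]{BS}, it induces a quasi-isometric embedding of a
half-space of $\HH^3$ into $Y$. A half-space contains balls of every radius.
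Identify these with concentric balls in $\HH^3$, and use $\Gamma$ to move the
images of their centers into a compact set. A diagonal argument on a net gives
a quasi-isometric embedding of $\HH^3$ into $Y$, and hence into $\Gamma$. Its
boundary map is quasisymmetric.
\end{proof}

We use the Lov\'asz local lemma in the following form~\cite{AS}. Suppose each
of finitely many events has probability at most $p$, and is independent of the
family of all but $D$ of the others. If $ep(D+1)\le1$, then with positive
probability none of the events occurs.

\begin{proof}[Proof of Lemma~\ref{lem-sep}]
Let $\bar f$ agree with $f$ at the vertices and be a minimizing geodesic on each
edge, and extend it over the squares by (G2). Let $\chi_Q:T\to[0,1]$ be a
$4/\ell(Q)$-Lipschitz function which equals one on $Q$ and vanishes outside the
$\ell(Q)/4$-neighborhood of $Q$. It vanishes on all squares disjoint from $Q$.
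Choose independent vectors $a_Q$ uniformly in the unit ball, and set
\[
 f'(z)=\Phi_t\Big(\sum_Q\chi_Q(z)a_Q,\ \bar f(z)\Big).
\]
The Lipschitz and displacement bounds always hold.

Let $Q,Q'$ be disjoint, $z\in Q$ and $z'\in Q'$. If we condition on all the
variables except $a_Q$, then $f'(z')$ is fixed, while the law of $f'(z)$ is at
most $C\vol_t$. So these points are $C\del$-close with probability at most
$C'\del^n$. Letting $z$ and $z'$ range over nets of relative spacing $\del$ in
the two squares, we find that \eqref{eq-sep} fails for $Q,Q'$ with probability
at most $C\del^{n-4}$.

Failure is possible only if $d_t(f(Q),f(Q'))\le C$, and it depends on at most
$26$ variables. Each variable is involved in at most $Cm$ such events. As
$n\ge5$, the local lemma applies when $\del$ is small in terms of $m$.
\end{proof}

\section{Random chains and the proof of Proposition~\ref{prop-spread}}
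\label{sec-spread}

Put $\beta=2N+1$ and $k_s(x,y)=(1+d_s(x,y))^{-\beta}$. By (G2),
$\int k_s(x,\cdot)\,d\vol_s\le C$. Moreover,
\begin{equation}\label{eq-conv}
 \int k_s(x,y)k_\sigma(y,z)\,d\vol_\sigma(y)\le Ck_s(x,z)
 \qquad\text{for }\sigma\ge s.
\end{equation}
This is clear if $D=d_s(x,z)\le1$. If $D>1$, it is clear for the part of the
integral where $d_s(x,y)\ge D/2$. On the remaining part
$k_\sigma(y,z)\le(e^{\sigma-s}D/2)^{-\beta}$, while
$\int k_s(x,\cdot)\,d\vol_\sigma\le Ce^{N(\sigma-s)}$.

For a continuous function $u:X\to\R$, write $\osc(u,A)=\sup_Au-\inf_Au$ and
$\osc_tu(y)=\osc(u,B_t(y,1))$, and define
\[
 \cE_{s,t}(u,x)=\int k_s(x,y)\,(\osc_tu(y))^2\,d\vol_t(y).
\]
We identify paths with their images when convenient. The next proposition,
proved in Section~\ref{sec-cap}, says that the discrete $2$-capacity between two
paths grows exponentially with the level.

\begin{prop}\label{prop-cap}
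There is $\kappa>0$ with the following property. Let $E,F$ be paths of
$d_s$-diameter at least one which meet $B_s(x,5e^b)$. Then for every continuous
$u$ and every integer $\tau\ge0$,
\[
 \dist(u(E),u(F))^2\le Ce^{-2\kappa\tau}\cE_{s,s+\tau}(u,x).
\]
\end{prop}

A {\em $t$-chain} is a sequence $x_0,\dots,x_r$, $r\ge1$, with
$d_t(x_{i-1},x_i)\le1$, together with positive weights $h_1,\dots,h_r$ such that
$\sum1/h_i\le1$. We regard each step as a minimizing geodesic. The {\em load}
of the chain is the measure $\lambda$ which places mass $h_i$ at $x_i$ for each
$i\ge1$. Note that $h_i\ge1$. The weight $h_i$ will bound the number of squares
needed to build a collar along the $i$th step.

For each $t$, fix a maximal $\frac13$-separated set $P_t$ in $(X,d_t)$. Given
levels $s<t$, let $\mu_x$ be the image of normalized $\vol_s$ on $B_s(x,1)$
under a nearest point map to $P_t$. The next lemma uses the duality between
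modulus and random paths; compare~\cite{AP}.

\begin{lem}\label{lem-chain}
For every $\eps>0$ and every large enough integer $\tau$, there is $L=L(\tau)$
with the following property. Suppose $d_s(x,x')\le1$ and $t=s+\tau$. Then there
is a random $t$-chain in $P_t$, of total load at most $L$, whose endpoints are
independent with laws $\mu_x$ and $\mu_{x'}$, and such that
\[
 \EE\lambda(\{p\})\le\eps\,k_s(x,p)\qquad\text{for all }p\in P_t.
\]
\end{lem}

\begin{proof}
For given $L$, all the chains in question lie in a finite set $P\subset P_t$.
The finitely supported random chains with the required law of endpoints form a
convex set. By the separation theorem in $\R^P$, it is enough to find, for each
probability vector $\phi$ on $P$, one such random chain with
\begin{equation}\label{eq-dual}
 \EE\sum_ih_i\,\frac{\phi(x_i)}{k_s(x,x_i)}<\eps.
\end{equation}

Extend $\phi$ by zero, and put $w(p)=(\phi(p)/k_s(x,p))^{1/2}+e^{-N\tau/2}$ for
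$p\in P_t$. Then $\sum_pk_s(x,p)w(p)^2\le C$. Draw the endpoints $p,p'$, and join
them by a chain in $P_t$ which minimizes $\ell=\sum_{i\ge1}w(x_i)$. Give it the
weights $h_i=\ell/w(x_i)$. Following a $d_s$-geodesic shows that
$\ell\le Ce^{b\tau}$. The total load is at most $\ell^2e^{N\tau}$, and this
determines $L$ independently of $P$ and $\phi$. The sum in \eqref{eq-dual} is at
most $\sum h_iw(x_i)^2=\ell^2$, so we must show that $\EE\ell^2$ is small.

Let $W(y)$ be the sum of $w$ over $P_t\cap B_t(y,1)$. Define the {\em cost} of a
path to be the integral of $W$ with respect to $d_t$-length, and let $D$ be the
resulting distance. Cutting a path into pieces of length $\frac13$ shows that
$\ell\le3D(p,p')+w(p')$. For $\sigma=s,s+1,\dots,t$, put
\[
 a_\sigma(y)=e^{-\kappa(t-\sigma)}
 \Big(\sum_{z\in P_t}k_\sigma(y,z)w(z)^2\Big)^{1/2}.
\]
Proposition~\ref{prop-cap}, applied to $u=D(E,\cdot)$, shows that
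\begin{equation}\label{eq-join}
 D(E,F)\le Ca_\sigma(y)
\end{equation}
whenever $E,F$ are paths of $d_\sigma$-diameter at least one which meet
$B_\sigma(y,5e^b)$.

Apply this to the first and last thirds of a minimizing $d_\sigma$-geodesic of
length three from $y$. We get a path $E_\sigma(y)$ which meets $B_\sigma(y,1)$,
has $d_\sigma$-diameter at least one, and costs at most $Ca_\sigma(y)$. For
$\sigma=t$ we may instead take a unit geodesic starting at $y$. Now use
\eqref{eq-join} to join $E_\sigma(y)$ to $E_{\sigma-1}(y)$ for $y=p,p'$, and to
join $E_s(p)$ to $E_s(p')$. This gives
\[
 \ell\le C\sum_{\sigma}\big(a_\sigma(p)+a_\sigma(p')\big).
\]
Since $\vol_s\le e^{-n(\sigma-s)}\vol_\sigma$, inequality \eqref{eq-conv} gives
$\EE k_\sigma(p,z)\le Ce^{-n(\sigma-s)}k_s(x,z)$, and likewise for $p'$. By
Minkowski's inequality,
\[
 (\EE\ell^2)^{1/2}\le C\sum_{\sigma}e^{-\kappa(t-\sigma)}e^{-n(\sigma-s)/2},
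\]
which tends to zero as $\tau\to\infty$.
\end{proof}

The {\em area measure} of a Lipschitz map from the disc to $(X,d_t)$ is the
push-forward to $X$ of its area element. The following is a local form of the
usual comparison between Riemannian and combinatorial area, and it has the same
proof~\cite{FF,Br}.

\begin{lem}\label{lem-disc}
Let $\gamma$ be a loop made of $t$-chains in $P_t$, with at least three steps
and combined load $\lambda$. Suppose $\gamma$ bounds a Lipschitz disc with area
measure $\alpha$. Then there are a disc $\Delta$, made of equilateral triangles
of side $\frac12$ with vertex degrees at most $C$, and a $C$-Lipschitz map
$G:\Delta\to(X,d_t)$, such that $G$ takes the successive boundary edges at
constant speed to the steps of $\gamma$, and
\[
 \area G^{-1}(B_t(y,2))\le C(\lambda+\alpha)(B_t(y,C))\qquad\text{for all }y.
\]
\end{lem}

\begin{proof}
Let $\mathcal K$ be the complex whose simplices are the subsets of $P_t$ of
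diameter at most $10$. It has bounded valence. A partition of unity
subordinate to the unit balls about $P_t$ gives a $C$-Lipschitz map
$X\to\mathcal K$. The image of a step from $x_{i-1}$ to $x_i$ lies in a simplex
containing both points. So, adding a piece of bounded area for each step, we
get a Lipschitz disc in $\mathcal K$ bounded by the edge loop $(x_i)$.

Push this disc into the $2$-skeleton by radial projections in the simplices of
dimension at least three, working down in dimension. Averaging over the center
of projection shows that it can be chosen off the disc, so that the area in that
simplex grows by at most a factor $C$. Thus the final area in a triangle with a
vertex $p$ is at most $C(\lambda+\alpha)(B_t(p,C))$.

By the area formula, each open triangle contains a point whose number of
preimages is at most $C$ times this area, with invertible derivative at every
preimage. Remove small discs about the preimages and retract the rest to the
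$1$-skeleton. This expresses the edge loop as a product of conjugates of
boundaries of triangles, one for each preimage. Van Kampen's lemma gives a
diagram whose faces correspond to some of these factors. Every edge of the
diagram lies on a face or on the boundary loop.

Attach an annulus with one square for each step, so that the diagram becomes a
disc, and subdivide barycentrically twice. Truncate each interior vertex,
replacing a vertex of degree $k$ by a $k$-gon. Triangulate all the resulting
polygons in zigzag fashion; the degrees are now bounded. Attach one more annulus
of bounded degree to restore one boundary edge per step. This is $\Delta$. Send
each vertex to the point of $P_t$ labelling a vertex of the cell it came from,
and extend using geodesics and (G2). Each triangle of $\Delta$ can be charged to
a face of the diagram or a step of $\gamma$ with nearby image, with at most $C$
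charges to each. The estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-spread}]
For a measure $\omega$ on $X$, write $\|\omega\|_t=\sup_y\omega(B_t(y,1))$.

\smallskip
{\em Step 1: random edges and discs.}
Take $\eps$ and $\tau$ as in Lemma~\ref{lem-chain}, to be fixed shortly, and put
$s_j=s+j\tau$. We assign a random $s_j$-chain to each edge of $\cQ$, by
induction on $j$. For $j=0$ it is a single step of weight one, joining the
images under $f$ of the endpoints.

To pass from $j$ to $j+1$, first move each vertex $x$ of the chains
independently according to $\mu_x$, taken for the levels $s_j<s_{j+1}$. Here
vertices are distinguished by their positions in the chains, except that a
vertex of $\cQ$ makes a single move, shared by all its edges. Then replace each
step by a chain from Lemma~\ref{lem-chain}, conditioned on the moved endpoints,
and multiply its weights by the weight of the old step. This preserves the
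condition $\sum1/h_i\le1$.

Fix $Q\in\cQ$. Let $\gamma_j$ be the loop formed by the chains of its edges, and
let $\lambda_j$ be their combined load. The two ends of each step move
independently, so
\begin{equation}\label{eq-load}
 \|\EE\lambda_{j+1}\|_{s_{j+1}}
 \le C\eps\sup_y\int k_{s_j}(\cdot,y)\,d\EE\lambda_j
 \le C\eps\|\EE\lambda_j\|_{s_j}.
\end{equation}

We also build Lipschitz discs $F_j$ bounded by $\gamma_j$, with area measures
$\alpha_j$ at level $s_j$. The disc $F_0$ is given by (G2). To get $F_{j+1}$,
compose $F_j$ with $\Phi=\Phi_{s_j}(a,\cdot)$, where $a$ is a new independent
vector, uniform in the unit ball. Then join $\Phi\circ\gamma_j$ to
$\gamma_{j+1}$ by an annulus with one quadrilateral for each step of $\gamma_j$.
By (G2), each quadrilateral can be chosen with area and diameter at most
$C(\tau)$ at level $s_{j+1}$.

By (G1), passing from level $s_j$ to level $s_{j+1}$ multiplies the area of any
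tangent $2$-plane by at most $e^{-(n-2)\tau}\,d\vol_{s_{j+1}}/d\vol_{s_j}$.
Together with (G5), this bounds the expected area of $\Phi\circ F_j$ in
$B=B_{s_{j+1}}(y,1)$, given $F_j$, by
\[
 Ce^{-(n-2)\tau}\vol_{s_{j+1}}(B)\,\alpha_j(B_{s_j}(y,2)).
\]
As all weights are at least one, we conclude that
\begin{equation}\label{eq-area}
 \|\EE\alpha_{j+1}\|_{s_{j+1}}\le Ce^{-(n-2)\tau}\|\EE\alpha_j\|_{s_j}
 +C(\tau)\|\EE\lambda_j\|_{s_j}.
\end{equation}

Fix $\eps$, and then $\tau$, so that the coefficients $C\eps$ in \eqref{eq-load}
and $Ce^{-(n-2)\tau}$ in \eqref{eq-area} are at most $\frac12$. From now on
constants may depend on $\tau$, but any dependence on $j$ is shown by a
subscript. For $j\ge1$, put $t=s_j$ and $\omega_Q=\lambda_j+\alpha_j$. Then
\[
 \|\EE\omega_Q\|_t\le Cj2^{-j},\qquad \omega_Q(X)\le C_j.
\]
The displacements at successive stages decrease geometrically in $d_s$, so
$F_j$ lies within $d_s$-distance $C$ of $f(Q)$.

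\smallskip
{\em Step 2: choosing an outcome.}
The construction can be generated by independent random variables attached to
the vertices, edges and squares of $\cQ$, so that $\omega_Q$ depends only on
those belonging to $Q$. For $y\in P_t$, let
\[
 \Omega_y=\sum_Q\omega_Q(B_t(y,2)).
\]
Only squares with $d_s(f(Q),y)\le C$ can contribute, and there are at most $Cm$
of these. So $\EE\Omega_y\le Cj2^{-j}m$. Color $\cQ$ with thirteen colors so that
squares of one color are disjoint. The summands of one color are independent
and at most $C_j$, so Hoeffding's inequality gives
\[
 \mathbb P\big(\Omega_y>\EE\Omega_y+2^{-j}m\big)\le13e^{-c_jm}.
\]
The event for $y$ shares no variables with the event for $y'$ unless
$d_s(y,y')\le C$. This holds for at most $C_j$ points $y'\in P_t$, a bound
independent of $m$. Only finitely many of the events are nonempty. Hence, if
$m\ge m_0(j)$, the local lemma gives an outcome with
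\begin{equation}\label{eq-total}
 \Big\|\sum_Q\omega_Q\Big\|_t\le Cj2^{-j}m.
\end{equation}

\smallskip
{\em Step 3: building a surface.}
Consider an edge $e$ whose chain has weights $h_1,\dots,h_r$. Put $a_1=a_r=1$
and $a_i=1/h_i$ for $1<i<r$, and let $\tilde a_i=\sum_l2^{-|i-l|}a_l$. Then
$\sum\tilde a_i\le9$. Cut $e$ into consecutive intervals $I_i$ of lengths
proportional to $\tilde a_i$. We have $|I_i|\ge|e|/(9h_i)$, consecutive lengths
are within a factor of two, and the end intervals have length at least $|e|/9$.
So any two intervals that meet, even on different edges, have comparable
lengths. Map $I_i$ at constant speed to the $i$th step.

Write $aQ$ for the square concentric with $Q$ of side $a\ell(Q)$. Let $A_Q$ be
the annulus between $\partial Q$ and $\partial(\frac12Q)$, with radial projection
$\pi:A_Q\to\partial Q$. On each trapezoid $\pi^{-1}(I_i)$, divide Euclidean
lengths by $|I_i|$. It then has width comparable to one, area at most $Ch_i$,
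and inner side of length $\frac12$. Glue to the inner boundary of $A_Q$ the disc
$\Delta$ given by Lemma~\ref{lem-disc} for $\gamma_j$ and $F_j$, and call the
result $\Sigma_Q$.

The discs $\Sigma_Q$ fit together along the edges of $\cQ$ to form a torus
$\Sigma$, with its path metric. Adjacent trapezoids have comparable scales and
the triangulations have bounded degree. So each point of $\Sigma$ is the center
of a chart which is $C$-bi-Lipschitz to the unit disc. Define $G:\Sigma\to X$ to
be $\gamma_j\circ\pi$ on $A_Q$, and the map of Lemma~\ref{lem-disc} on $\Delta$.
It is $C$-Lipschitz for $d_t$, and \eqref{eq-total} gives
\begin{equation}\label{eq-sigma}
 \area G^{-1}(B_t(y,2))\le Cj2^{-j}m\qquad\text{for all }y.
\end{equation}
Also $\area\Sigma_Q\le C_j$.

\smallskip
{\em Step 4: parametrizing it.}
By the measurable Riemann mapping theorem and uniformization, there is a
conformal homeomorphism $\varphi$ from the interior of $\Sigma_Q$ to a plane
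domain. On the interior of $A_Q$ it is conformal in the Euclidean sense.

The restriction of a conformal embedding of a plane domain to a compact subset
extends to a quasiconformal map of the sphere, with dilatation depending only
on the domain and the subset~\cite[Theorem II.8.1]{LV}. The annuli $A_Q$ are all
similar. So there is a quasiconformal map $\Psi$ of the sphere, with absolutely
bounded dilatation, which agrees with $\varphi$ near $\partial(\frac34Q)$.
Define $\psi:Q\to\Sigma_Q$ to be $\varphi^{-1}\circ\Psi$ on $\frac34Q$ and the
identity elsewhere. These maps combine to give a homeomorphism
$\psi:T\to\Sigma$ which is $C$-quasiconformal, with $C$ independent of $j$.

Put $f'=G\circ\psi$. For a small constant $c_1$, let $\cQ'$ consist of the
maximal dyadic squares $Q'$ with $\diam\psi(3Q')\le c_1$. This is a finite
tiling. Since $\diam\Sigma_Q\ge c$, it properly subdivides each square of $\cQ$.
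It is balanced: if $Q''\in\cQ'$ met $Q'$ and $\ell(Q'')\le\ell(Q')/4$, then the
triple of the parent of $Q''$ would lie in $3Q'$, contrary to maximality. Also
$\diam_tf'(Q')\le Cc_1\le1$. So $(f',\cQ')$ is a $t$-mesh, and $d_s(f,f')\le C$.

Each $\psi(Q')$ has area at least $c$. To see this, take the chart centered at
the image of the center of $Q'$, and lift $\psi^{-1}$ to a map from this chart to
$\R^2$. It is uniformly quasisymmetric on the disc of half the
radius~\cite[Theorem 11.14]{He}. If $c_1$ is small, it follows that the image of
that disc contains $7Q'$. By maximality $\diam\psi(7Q')>c_1$, so quasisymmetry
shows that $\psi(Q')$ contains a ball of definite radius.

By \eqref{eq-sigma}, the multiplicity of $(f',\cQ')$ is therefore at most
$Cj2^{-j}m$. Fix $j$ so that this is at most $m/2$. Each $Q\in\cQ$ contains at
most $C_j$ squares of $\cQ'$. Since the tiling is balanced, their sides are at
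least $c_j\ell(Q)$. The proposition follows, with $\tau_0=j\tau$ and
$m_0=m_0(j)$.
\end{proof}

\section{Functions of finite energy and the proof of
Proposition~\ref{prop-cap}}\label{sec-cap}

We say that a continuous function $u$ on $X=Z\setminus\{q\}$ has {\em finite
energy} if, for every compact $K\subset X$ and every $a\ge1$, the sums
\[
 \sum_{p\in P}\osc(u,B_\varrho(p,ar))^2
\]
are bounded over all small $r>0$ and all $r$-separated sets $P\subset K$. Then
$u\circ g$ has finite energy on $Z\setminus\{g^{-1}q\}$ for each $g\in\Gamma$. By
(G1) and (G4), the condition is equivalent to the following: for all $K$ and all
$a,a'>0$, the sums $\sum_{p\in P}\osc(u,B_\sigma(p,a))^2$ are bounded over
integers $\sigma\ge0$ and sets $P\subset K$ which are $a'$-separated in
$d_\sigma$.

We call $u$ {\em monotone} if, on the closure of each open set of
$d_0$-diameter less than $\frac12$, it attains its maximum and its minimum on
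the boundary. We will show that monotone functions of finite energy are
constant, and that a failure of Proposition~\ref{prop-cap} would produce a
nonconstant one.

\begin{lem}\label{lem-cross}
Let $v$ and $w$ have finite energy on $Z\setminus\{q\}$ and $Z\setminus\{q'\}$,
and let $a_1<a_2$ and $c_1<c_2$. Then no loop in $Z\setminus\{q,q'\}$ consists of
four consecutive paths on which, respectively, $v<a_1$, $w<c_1$, $v>a_2$ and
$w>c_2$.
\end{lem}

\begin{proof}
The image of such a loop under $H=(v,w)$ winds once about each point $\zeta$ of
the rectangle $(a_1,a_2)\times(c_1,c_2)$. Since $n\ge3$, the loop bounds a
singular disc in $Z\setminus\{q,q'\}$. Let $K$ be a compact neighborhood of the
disc in this set.

Cover $K$ by the $r$-balls $B$ about a maximal $r$-separated subset. Each $H(B)$
lies in a rectangle of area $\osc(v,B)\osc(w,B)$, and the sum of these areas
stays bounded as $r\to0$. By Fatou's lemma, almost every $\zeta$ lies in
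boundedly many of the rectangles along some sequence $r\to0$. For such $\zeta$,
the set $K\cap H^{-1}(\zeta)$ is finite. Since $n\ge3$, we can push the disc off
this set, keeping it in $K$ and fixing its boundary. So the winding number about
$\zeta$ is zero, a contradiction.
\end{proof}

\begin{lem}\label{lem-const}
A monotone function $u$ of finite energy is constant.
\end{lem}

\begin{proof}
Suppose not. Let $S\subset X$ be the closed set of points near which $u$ is not
constant. Note that $u(X\setminus S)$ is countable. The stabilizer of $q$ in
$\Gamma$ is trivial or infinite cyclic, so it has at most one limit point in
$X$. A point does not separate $X$, so we can choose $z_0\in S$ which is not such
a limit point.

Put $\rho=r_0/100$ and $\del=\rho e^{-7b}$. For $z\in S$ and an integer
$\sigma\ge0$, call $(z,\sigma)$ {\em bad} if there is a level set of $u$ which
comes within $d_\sigma$-distance $\del$ of every point of
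$S\cap B_\sigma(z,r_0)$. Otherwise call it {\em good}.

\begin{claim}
There are good pairs $(z_j,\sigma_j)$ with $z_j\to z_0$ and $\sigma_j\to\infty$.
\end{claim}

Let $\theta(z,\sigma)=\osc(u,B_\sigma(z,\rho))>0$. Suppose $(z,\sigma)$ is bad,
with level set $\{u=a\}$. On $B_\sigma(z,\rho)$, the function $u$ takes some
value $a'\notin u(X\setminus S)$ with $|a'-a|\ge\theta(z,\sigma)/3$. The
$d_\sigma$-spheres about $z$ of radii $10\rho,20\rho,\dots,100\rho$ are
connected. So, by monotonicity, each contains a point $z'$ with $u(z')=a'$. This
point lies in $S$, and hence within $\del$ of $\{u=a\}$. By (G1),
\[
 \theta(z',\sigma+7)\ge\theta(z,\sigma)/3.
\]
Call these ten pairs $(z',\sigma+7)$ the children of $(z,\sigma)$.

Start from $(z_0,\sigma)$ and suppose that we only ever meet bad pairs. The
descendants of a child stay within $r_0\sum_{l\ge1}e^{-7l}<\rho$ of it, measured
at the level of its parent. So the $k$th generation consists of $10^k$ points of
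$B_\sigma(z_0,2r_0)$ which are $\rho$-separated at level $\sigma+7k$. The sum of
$\theta^2$ over them is at least $(10/9)^k\theta(z_0,\sigma)^2$, which
contradicts finite energy. Thus we meet a good pair. Letting $\sigma\to\infty$
proves the claim.

Consider the frame at $q$ with base point $z_j$, renormalized so that level
$\sigma_j$ becomes level zero. By (G3), after passing to a subsequence there are
$g_j\in\Gamma$ such that the translates of these pointed frames by $g_j^{-1}$
converge. In particular, $q_j=g_j^{-1}q$ tends to some $q_\infty$, and
$g_jo\to z_0$ for $o\in Y$. We may assume that the sets
$g_j^{-1}(S\cap B_{\sigma_j}(z_j,r_0))$ converge to a compact set
$S_\infty\subset Z\setminus\{q_\infty\}$. Put $B=B_0(z_0,\frac15)$. Since
$d_{\sigma_j}(z_j,X\setminus B)\to\infty$, the sets $g_j^{-1}(Z\setminus B)$
shrink to $q_\infty$.

If $q_j=q_\infty$ for all large $j$, then these $g_j$ lie in one coset of the
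stabilizer of $q$, and $z_0$ is a limit point of that stabilizer. This was
excluded. So we can fix a large $i$ with $q_i\notin S_\infty\cup\{q_\infty\}$,
such that $g_iS_\infty$ comes within $d_{\sigma_i}$-distance $\del$ of every
point of $S\cap B_{\sigma_i}(z_i,r_0)$. As $(z_i,\sigma_i)$ is good, the function
$w=u\circ g_i$ is not constant on $S_\infty$. Choose $y\in S_\infty$ with
$w(y)\ne w(q_\infty)$. Take open coordinate balls $A\ni y$ and $U\ni q_\infty$,
with closures missing $q_i$, such that the intervals $w(\overline A)$ and
$w(\overline U)$ are disjoint.

For large $j$, the ball $A$ meets $g_j^{-1}S$, and
$g_j^{-1}(Z\setminus B)\subset U$. Put $v=u\circ g_j$. It is not constant on $A$,
so there are $y_1,y_2\in A$ and numbers $a_1,a_2$ with $v(y_1)<a_1<a_2<v(y_2)$.
By monotonicity, no component of $\{u<a_1\}$ or $\{u>a_2\}$ is contained in $B$.
Hence $y_1$ is joined to $U$ by a path in $\{v<a_1\}$, and $y_2$ is joined to $U$
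by a path in $\{v>a_2\}$. These sets are open, so we may assume that the paths
miss $q_i$. Join their initial points in $A$ and their final points in
$U\setminus\{q_j\}$. The resulting loop, suitably oriented, contradicts
Lemma~\ref{lem-cross}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-cap}]
Let $R(\tau)$ be the least constant such that
\[
 \dist(u(E),u(F))^2\le R(\tau)\,\cE_{s,s+\tau}(u,x)
\]
for all frames and all $s,x,E,F,u$ as in the statement. Moving along geodesics
in steps of length $\frac12$ shows that
\begin{equation}\label{eq-local}
 \osc(u,B_t(y,a))^2\le C(a)\int_{B_t(y,a+1)}(\osc_tu)^2\,d\vol_t.
\end{equation}
So $R(\tau)$ is finite.

\smallskip
{\em Step 1: straightening $u$.}
After an affine change and a truncation, we need only consider $u:X\to[0,1]$
with $u=0$ on $E$ and $u=1$ on $F$. Define the path envelopes
\[
 u_1(y)=\inf_{\gamma:\,y\to E}\ \max_\gamma u,\qquad
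 u_2(y)=\sup_{\gamma:\,y\to F}\ \min_\gamma u_1.
\]
If $y,y'$ lie in a path connected set $A$, then $u_1(y)\ge\inf_Au$ and
$u_1(y')\le\max\{u_1(y),\sup_Au\}$. So $\osc(u_1,A)\le\osc(u,A)$, and similarly
$\osc(u_2,A)\le\osc(u_1,A)$. Thus both functions are continuous and have no more
energy than $u$. They equal $0$ on $E$ and $1$ on $F$, and $u_2\le u_1$.

By the definitions, each point of $\{u_2>a\}$ is joined to $F$ within that set,
and each point of $\{u_1<a\}$ is joined to $E$ within that set. The same holds
for $\{u_2<a\}$ and $E$. Indeed, suppose $u_2(y)<a'<a\le u_1(y)$. Follow any
path from $y$ towards $E$ until $u_1$ first equals $a'$. On this part
$u_1\ge a'$, and so $u_2<a'$, since otherwise $u_2(y)\ge a'$. Then continue to
$E$ within $\{u_1<a\}$.

We may therefore replace $u$ by $u_2$. Then every point of a strict sublevel or
superlevel set of $u$ lies on a path in that set of $d_s$-diameter at least one.
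This has two consequences. First, $u$ satisfies the maximum and minimum
principles on open sets of $d_s$-diameter less than one. Second, we can apply
the definition of $R$ to such paths through any two points of $B_\sigma(z,1)$.
With $t=s+\tau$, this gives
\begin{equation}\label{eq-osc}
 (\osc_\sigma u(z))^2\le R(t-\sigma)\,\cE_{\sigma,t}(u,z)
 \qquad(z\in X,\ \sigma=s,s+1,\dots,t).
\end{equation}
Integrating and using \eqref{eq-conv}, we get
\begin{equation}\label{eq-coarse}
 \cE_{s,\sigma}(u,x)\le CR(t-\sigma)\,\cE_{s,t}(u,x).
\end{equation}
Since $1\le R(\sigma-s)\cE_{s,\sigma}(u,x)$, it follows that
$R(\tau+\tau')\le CR(\tau)R(\tau')$ for all $\tau,\tau'$. So the proposition
holds unless $R$ is bounded away from zero. Suppose that it is.

\smallskip
{\em Step 2: a limit function.}
There are $\tau_i\to\infty$ such that $R(\tau)\le CR(\tau_i)$ for all
$\tau\le\tau_i$: use record values if $R$ is unbounded, and any sequence
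otherwise. Choose frames, points $x_i$ and straightened functions $v_i$, with
$s=0$, such that $\cE_{0,\tau_i}(v_i,x_i)\le2/R(\tau_i)$. Put
$d\nu_i=R(\tau_i)(\osc_{\tau_i}v_i)^2\,d\vol_{\tau_i}$. By \eqref{eq-osc}, for
integers $0\le\sigma\le\tau_i$,
\begin{equation}\label{eq-nu}
 \int k_0(x_i,\cdot)\,d\nu_i\le2,\qquad
 (\osc_\sigma v_i(z))^2\le C\int k_\sigma(z,\cdot)\,d\nu_i.
\end{equation}

We show that the $v_i$ are asymptotically equicontinuous. Let $z\in B_0(x_i,a)$,
so that $\int k_0(z,\cdot)\,d\nu_i\le C(a)$. Fix positive integers $l$ and $J$,
and let $\tau_i\ge J+l$. For $1\le\sigma\le J$, let $S_\sigma$ be the sphere
$\partial B_\sigma(z,r_0)$, and put
\[
 K_\sigma(p)=\sup_{y\in S_\sigma}k_{\sigma+l}(y,p)
 \le\big(1+e^l|d_\sigma(z,p)-r_0|\big)^{-\beta}.
\]
For given $p$, at most two values of $\sigma$ have
$r_0/2\le d_\sigma(z,p)\le2r_0$, and for these $K_\sigma(p)\le Ck_0(z,p)$. For
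all the others, $K_\sigma(p)\le Ce^{-\beta l}k_0(z,p)$. Averaging over $\sigma$,
we find one with
\[
 \int K_\sigma\,d\nu_i\le C(a)\big(J^{-1}+e^{-\beta l}\big).
\]
The sphere $S_\sigma$ is connected, and is covered by at most $Ce^{Nl}$ balls
$B_{\sigma+l}(y,1)$ with $y\in S_\sigma$. The maximum and minimum principles and
\eqref{eq-nu} now give
\[
 \osc(v_i,B_J(z,r_0))\le\osc(v_i,S_\sigma)
 \le C(a)\,e^{Nl}\big(J^{-1}+e^{-\beta l}\big)^{1/2}.
\]
As $\beta>2N$, we can make this arbitrarily small by choosing first $l$ and then
$J$.

By (G3) and the Arzel\`a--Ascoli argument, after translating by $\Gamma$ and
passing to a subsequence, the pointed frames converge and the $v_i$ converge
locally uniformly to a continuous function $u$ in the limit frame. Each $v_i$
takes the values $0$ and $1$ on $B_0(x_i,5e^b)$, so $u$ is not constant. The
maximum and minimum principles pass to the limit, so $u$ is monotone.

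Finally, \eqref{eq-coarse} gives $\cE_{0,\sigma}(v_i,x_i)\le C$ for all integers
$0\le\sigma\le\tau_i$. By \eqref{eq-local}, the sums
$\sum_{p\in P}\osc(v_i,B_\sigma(p,a+1))^2$, over $a'$-separated subsets of a
fixed compact set, are bounded independently of $i$ and $\sigma$. Letting
$i\to\infty$ for each $\sigma$, we see that $u$ has finite energy. This
contradicts Lemma~\ref{lem-const}.
\end{proof}

{\em Remark 1:} Corollary~\ref{cor-main} fails in every dimension for general
Hadamard manifolds of pinched negative curvature. The obstruction is the one
measured by Pansu's $L^p$-cohomology~\cite{Pa}. Give $\R\times\R^n$ the metric
$dt^2+\sum_{i=1}^ne^{2\cdot3^it}dx_i^2$. Its punctured boundary is $\R^n$ with
the metric $\max_i|x_i-x_i'|^{3^{-i}}$. Suppose that $f$ embeds a square
quasisymmetrically in this space, and let $x_i\circ f$ be its last nonconstant
coordinate. The image is covered by the $r$-balls about a maximal $r$-separated
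set. There are $O(r^{-(3+\dots+3^i)})$ of these, and on each $x_i$ oscillates by
$O(r^{3^i})$. So the sum of the squared oscillations tends to zero with $r$. By
quasisymmetry, the preimages of the balls have bounded sum of squared diameters.
Integrating over lines parallel to the sides and using the Cauchy--Schwarz
inequality, we find that $x_i\circ f$ is constant, a contradiction.

\smallskip
{\em Remark 2:} Propositions~\ref{prop-spread} and~\ref{prop-cap} hold whenever
$\dim M\ge4$; only Lemma~\ref{lem-sep} needs $\dim M\ge6$. In dimension three,
Corollary~\ref{cor-main} follows from geometrization. Our argument leaves
dimensions four and five open.

\end{document}
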